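# The zeroth law of turbulence for the stochastic 3D hypodissipative Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vanishing viscosity limit of
$$\mathrm du+\big(\operatorname{div}(u\otimes u)+\nabla p+\nu(-\Delta)^{\gamma}u\big)\mathrm dt=f\,\mathrm dt+\mathrm dB,\qquad \operatorname{div}u=0,$$
on $\mathbb T^3$, with $0<\gamma<1/3$ and a forcing that does not depend on $\nu$. For $f=0$ and every nonzero, spatially regular Wiener process $B$, we construct probabilistically strong Leray–Hopf solutions that satisfy the pathwise energy *equality*. Their mean energy is bounded uniformly in $\nu$, and their mean viscous dissipation converges to the injection rate, over times of length $\exp(\nu^{-c})$. For $B=0$ and every nonzero steady force, the corresponding statement holds for all time. We also show that the strong inviscid limits of solutions with energy equality are exactly the dissipative solutions of the stochastic Euler equations. The proof uses convex integration, with the energy of each perturbation chosen by a feedback equation.

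## 1. Introduction

### 1.1. Background and motivation

A fluid stirred at large scales is observed to keep a bounded kinetic energy as the viscosity decreases, while viscosity goes on removing energy at the rate at which it is supplied. This is the zeroth law of turbulence, on which Kolmogorov's theory rests; see [Fri95, DF02]. The effect is nonlinear. For the Stokes equations with a white-in-time force, the energy grows to order $\nu^{-1}$ in a time of order $\nu^{-1}$.

**Problem 1.1.** Fix a forcing independent of $\nu$.

(a) Are there Leray–Hopf solutions with uniformly bounded energy and non-vanishing mean viscous dissipation, over times much longer than $\nu^{-1}$?

(b) Which Euler flows are inviscid limits of Leray–Hopf solutions, and is their loss of energy the limit of the viscous dissipation?

For the classical viscosity, Bruè and De Lellis [BDL23] constructed solutions with anomalous dissipation in finite time. Later work reached Onsager-critical regularity, long-time averages and other geometries [Che23, CP25, Li26]. In these constructions the force is built together with the solution and depends on $\nu$. Whether it can be independent of viscosity or of time is asked in [BDL23, Section 2]. For additive noise, a weak form of (a) is the hypothesis under which the 4/5 law is derived in [BCPW19]; see also the discussion in [HZZ25]. As for (b), Buckmaster and Vicol [BV19] showed that Hölder continuous Euler flows are limits of weak Navier–Stokes solutions, but these are not known to be Leray–Hopf solutions.

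For the dissipation $(-\Delta)^\gamma$, Leray–Hopf solutions were obtained by convex integration in [CDD18] for $\gamma<1/5$ and by De Rosa [DR19] for $\gamma<1/3$. The latter paper is the closest earlier work. It produces some dissipative Euler flows as limits of Leray–Hopf solutions that are bounded in $C^\beta$ with $\beta>\gamma$. The viscous dissipation of such a sequence tends to zero, and the energy disappears through strict inequality in the energy balance. To our knowledge, both parts of Problem 1.1 have therefore been open for hypodissipation too.

This suggests the question: *can convex integration produce solutions in which viscosity accounts for all of the lost energy?* We show that it can, for every $\gamma<1/3$. This gives:

- the zeroth law for arbitrary additive noise on exponentially long time intervals, and for arbitrary steady forces on $[0,\infty)$;
- a characterization of the strong inviscid limits, with no auxiliary force.

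### 1.2. Main results

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, $\Lambda=(-\Delta)^{1/2}$ and $0<\gamma<1/3$. We consider
$$\mathrm du+\big(\operatorname{div}(u\otimes u)+\nabla p+\nu\Lambda^{2\gamma}u\big)\mathrm dt=f\,\mathrm dt+\mathrm dB,\qquad\operatorname{div}u=0.\tag{1.1}$$
We write $L^2_\sigma$ for the square integrable fields with zero mean and zero divergence, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. The force $f\in C^1\cap L^2_\sigma$ is independent of time. The noise $B$ is a $GG^*$-Wiener process in $L^2_\sigma$, and we assume throughout that
$$\operatorname{Tr}\big((\mathrm I-\Delta)^{s_0}GG^*\big)<\infty\quad\text{for some }s_0>7/2 .$$
Its injection rate is $\varepsilon_B=\frac12\operatorname{Tr}(GG^*)$. Adaptedness refers to the normal filtration of $B$, so all solutions are probabilistically strong.

**Definition 1.2.** Let $\nu\ge0$ and let $\mathfrak t$ be a stopping time. A *solution* on $[0,\mathfrak t]$ is an adapted process $u$, continuous in $L^2_\sigma$, such that almost surely
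$$\langle u(t)-u(0)-B(t),\psi\rangle=\int_0^t\big(\langle u,u\cdot\nabla\psi-\nu\Lambda^{2\gamma}\psi\rangle+\langle f,\psi\rangle\big)\mathrm ds$$
for all $t\le\mathfrak t$ and all smooth divergence-free $\psi$. The *energy loss* of a continuous adapted process $u$ is
$$\mathcal D_u(t)=\tfrac12\|u(0)\|^2-\tfrac12\|u(t)\|^2+\int_0^t\langle f,u\rangle\,\mathrm ds+\int_0^t\langle u,\mathrm dB\rangle+\varepsilon_Bt .$$
For $\nu=0$, a solution is *dissipative* if $\mathcal D_u$ is almost surely nondecreasing. For $\nu>0$, it satisfies the *energy equality* if almost surely
$$\mathcal D_u(t)=\nu\int_0^t\|\Lambda^\gamma u\|^2\,\mathrm ds\quad\text{for all }t\le\mathfrak t.\tag{1.2}$$

A solution with energy equality is in particular a Leray–Hopf solution. Our first result concerns white-in-time forcing.

**Theorem 1.3.** *Let $f=0$, $G\neq0$ and $0<\beta<\gamma$. There are constants $c,C,C_*,L_0>0$, an adapted process $W$ and stopping times $\mathfrak t_L$, $L\ge L_0$, all independent of $\nu$, with*
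$$\sup_{t\ge0}\mathbf E\,e^{c\sqrt{W(t)}}<\infty,\qquad\mathbf P(\mathfrak t_L\le T)\le C(1+T)e^{-L^c}\quad(T\geq0),\tag{1.3}$$
*such that the following holds. For $0<\nu\le L^{-C_*}$, equation (1.1) has a solution $u$ with energy equality on $[0,\mathfrak t_L]$, and on this interval*
$$\|u(t)\|^2\le5W(t),\qquad\|u(t)\|_{C^\beta}\le L^{C_*}.$$
*Moreover, for $1\le T\le e^{L^c/2}$,*
$$\mathbf E\|u(T\wedge\mathfrak t_L)\|^2\le C,\qquad\Big|\frac1T\,\mathbf E\int_0^{T\wedge\mathfrak t_L}\nu\|\Lambda^\gamma u\|^2\,\mathrm dt-\varepsilon_B\Big|\le\frac CT.\tag{1.4}$$

The choice $L=\nu^{-1/C_*}$ gives the zeroth law up to times exponential in a power of $1/\nu$. Keeping $L$ fixed gives anomalous dissipation with a $C^\beta$ bound independent of $\nu$. The threshold $\gamma$ for $\beta$ is sharp, since a uniform bound in $C^\beta$ with $\beta>\gamma$ implies $\nu\|\Lambda^\gamma u\|^2\lesssim\nu$.

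For steady forces no stopping time is needed.

**Theorem 1.4.** *Let $B=0$, $f\ne0$, $0<\beta<\gamma$ and $\varepsilon>0$. For every sufficiently large $E$ and every $\eta>0$ there are $\nu_0,C>0$ with the following property. For $0<\nu\le\nu_0$, equation (1.1) has a solution with energy equality on $[0,\infty)$ such that, for all $0\le s\le t$,*
$$\|u(t)\|_{C^\beta}\le C,\qquad\big|\tfrac12\|u(t)\|^2-E\big|\le\eta,\qquad\Big|\nu\int_s^t\|\Lambda^\gamma u\|^2-\varepsilon(t-s)\Big|\le\eta(2+t-s).$$

The next theorem answers Problem 1.1(b) for convergence in $C_tL^2$. It allows any $f$ and $B$ as above, including $f=B=0$.

**Theorem 1.5.** *Let $\mathfrak s$ be a bounded stopping time and let $u$ be an adapted continuous $L^2_\sigma$-valued process on $[0,\mathfrak s]$. The following are equivalent.*

(i) *$u$ is a dissipative solution of (1.1) with $\nu=0$.*

(ii) *There are stopping times $\mathfrak t_\nu\le\mathfrak s$ and solutions $u^\nu$ of (1.1) with energy equality on $[0,\mathfrak t_\nu]$ such that, as $\nu\to0$, $\mathbf P(\mathfrak t_\nu=\mathfrak s)\to1$ and $\sup_{t\le\mathfrak t_\nu}\|u^\nu(t)-u(t)\|\to0$ in probability.*

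*In this case $\nu\int_0^t\|\Lambda^\gamma u^\nu\|^2\to\mathcal D_u(t)$ in probability, uniformly in $t\le\mathfrak t_\nu$.*

In particular, the energy lost by the $C^{1/3-}$ dissipative Euler flows of [BDSV19, LLZ25] is a limit of viscous dissipation.

The exponent $1/3$ corresponds to the Kolmogorov length $\nu^{3/4}$. In fact the classical viscosity may be kept almost down to that length.

**Corollary 1.6.** *Let $0<\beta<1/3$ and $0<\omega<3/4$. There are Fourier multipliers $A_\nu$, with positive unbounded symbols and equal to $-\nu\Delta$ at frequencies $|\xi|\le\nu^{-\omega}$, such that Theorems 1.3–1.5 hold for this $\beta$ with $A_\nu$ and $\langle A_\nu u,u\rangle$ in place of $\nu\Lambda^{2\gamma}$ and $\nu\|\Lambda^\gamma u\|^2$.*

**Remark 1.7.** These are existence results, and the initial data of the viscous solutions come from the construction. We do not treat $\gamma=1$: in Corollary 1.6 the dissipation takes place in the range where the operator has been changed. For white noise we do not obtain exactly stationary solutions. Our construction needs a reserve of small-scale energy, which is exhausted if the noise stays small for long enough.

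### 1.3. Ideas of the proofs

We start from the energy iteration of H. Lü, L. Lü and R. Zhu [LLZ25]. They run the scheme of [Ise18, BDSV19] pathwise and put the accumulated work of the noise into the inductive energy estimate. They control that work by using the equation, a time mollification of the noise and integration by parts. The energy they prescribe is thus a functional of the past of the solution.

We put the accumulated viscous dissipation into the same functional. Unlike the work, this term is not perturbative. A wave of energy $\rho$ and frequency $\lambda$ dissipates at a rate comparable to $\nu\lambda^{2\gamma}\rho$, which exceeds the error allowed at the next step. We therefore track the rate $D$ at which energy is lost but not yet dissipated by viscosity, and choose $\rho$ from an equation of the approximate form
$$\dot\rho=D-D'-\nu\lambda^{2\gamma}\rho .$$
Here $D'\ll D$ is the rate left to later steps. The equation is damped, so $\rho$ stays in a fixed range and no error accumulates in time.

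The iteration has three phases. In the first, viscosity is negligible and $D$ is almost constant. In one special step the frequency is raised so that the new wave dissipates nearly all of $D$. The remaining steps drive $D$ to zero and converge in $H^\gamma$.

We also need a large-scale flow whose Reynolds stress can be paid for by the available small-scale energy $k$, although the noise is unbounded. We use the eddy viscosity of Smagorinsky [Sma63], with a mixing length determined by $k$ and the enstrophy. Any growth of the enstrophy then forces $k$ to grow, which yields a Lyapunov function.

### 1.4. Further relevant literature

Non-uniqueness for stochastic hypodissipative equations was proved in [RS23] for additive noise, outside the Leray–Hopf class. It was proved in [LRS24] for transport noise and small $\gamma$, with an energy inequality. Non-unique Leray–Hopf solutions with energy equality for the unforced classical equations at fixed viscosity are constructed in [HQSZ26] by a different method.

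The gluing technique that we use is due to Isett [Ise18], and Mikado flows are due to Daneri and Székelyhidi [DS17]. Sections 4 and 5 adapt the estimates of [BDSV19]. The temporal concentration of the stress in Section 7 is in the spirit of Cheskidov and Luo [CL22].

### 1.5. Organization of the paper

Section 2 fixes notation and parameters. Section 3 states the iterative proposition and deduces the main results. That proposition is proved in Sections 4–6. Section 7 constructs the first iterate, and Section 8 the large-scale flow for Theorem 1.3. Standard tools are stated in Appendix A.

## 2. Preliminaries

### 2.1. Notations

The time interval $I$ is $[0,T]$ or $[0,\infty)$, and estimates hold at every time in $I$. The spatial $C^s$ norm is $\|\cdot\|_s$, and $\|F\|_{H^s}=\|\Lambda^sF\|$. Integrals without limits are over $\mathbb T^3$. We write $F^{\otimes2}=F\otimes F$, and $F_\ell$ for the spatial mollification of $F$ at scale $\ell$ with a fixed even kernel.

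All velocities and forces have zero mean and zero divergence. The Leray projection is $\mathbb P$, and $\mathcal R$ is the inverse divergence of Appendix A. A *stress* is a symmetric matrix field, measured in the Frobenius norm. Stresses enter equations only under $\mathbb P\operatorname{div}$, so we pass to their trace-free parts without comment.

We write $A=\nu\Lambda^{2\gamma}$ with $0<\nu\le1$. We use only that $A$ is a Fourier multiplier with an even symbol such that, for some $K\ge1$ and all $\epsilon>0$,
$$0\le\hat A(\xi)\le\nu|\xi|^{2\gamma}\ \text{ with equality for }|\xi|\ge K,\qquad\|AF\|_0\le C_\epsilon\nu\|F\|_{2\gamma+\epsilon}.\tag{2.1}$$
No constant below depends on $\nu$, $K$ or $I$.

Each step of the construction has a large parameter $\Theta$, a length $\ell\le1$, a time scale $\tau$ and a velocity $\bar u$. Put $\bar D_t=\partial_t+\bar u\cdot\nabla$. We write

- $X\prec Y$ if $X\le C_\epsilon\Theta^\epsilon Y$ for every $\epsilon>0$;
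- $F=\mathcal O(X)$ if $\|F\|_N\prec X\ell^{-N}$ for every $N\ge0$;
- $F=\mathcal O_*(X)$ if $F=\mathcal O(X)$ and $\bar D_tF=\mathcal O(X/\tau)$.

Both classes are multiplicative. If $\nabla\bar u=\mathcal O(1/\tau)$ and $F=\mathcal O_*(X)$, then $\nabla F=\mathcal O_*(X/\ell)$. For fixed $c>0$, the bound $X\prec\Theta^{-c}Y$ implies $X\le Y$ once $\Theta$ is large. We use this implication finitely many times in each step. Finally,
$$t_i=i\tau,\qquad I_i=[t_i+\tau/3,\,t_i+2\tau/3].$$

A construction is *causal* if its output on $[0,t]$ is a Borel function of its input on $[0,t]$, and this function is the same for every $I$ containing $t$. With deterministic parameters, a causal construction sends adapted processes on $[0,\mathfrak t]$ to adapted processes.

### 2.2. Parameters and their restrictions

Fix $0<\beta<\gamma<1/3$. Choose $\kappa\in(0,1/3)$ so small that
$$\sigma:=\frac{2\gamma}{1-\gamma}(1+2\kappa)\quad\text{satisfies}\quad(1+3\kappa)\sigma<1,\quad2\beta(1+3\kappa)<(1-\beta)\sigma.$$
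Next choose $\gamma'\in(\gamma,1)$ with $2\gamma'(1+\kappa)<(1-\gamma')\sigma$. Then take $\alpha>0$ such that $100\alpha$ is smaller than each of
$$1-(1+3\kappa)\sigma,\quad(1-\sigma)\kappa,\quad\gamma\kappa^2,\quad(1-\beta)\sigma-2\beta(1+3\kappa),\quad(1-\gamma')\sigma-2\gamma'(1+\kappa).\tag{2.2}$$
We always write $\Gamma=\Theta^\alpha$. We also set $c_0=r_0/18$, where $r_0$ is the geometric constant in (A.5).

## 3. Main iterative proposition and proof of the main results

### 3.1. The pathwise energy balance

Let $\mathrm dz=-z\,\mathrm dt+\mathrm dB$ with $z(0)=0$, and put $h=f+z-Az$. Almost surely $z$ is continuous in $C^2$ and $h$ is continuous in $C^1$. The process $u=v+z$ solves (1.1) when $v$ solves
$$\partial_tv+\mathbb P\operatorname{div}(v+z)^{\otimes2}+Av=h+\mathbb P\operatorname{div}R\tag{3.1}$$
with $R=0$. Define
$$P(v)=\langle h,v\rangle-\langle v,(v+z)\cdot\nabla z\rangle-\langle Av,v\rangle .$$
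A smooth solution of (3.1) satisfies
$$\frac{\mathrm d}{\mathrm dt}\tfrac12\|v\|^2=P(v)-\int R:\nabla v.\tag{3.2}$$

**Lemma 3.1.** *Let $v\in C([0,\mathfrak t];C^{\gamma'})$ be adapted and solve (3.1) with $R=0$. If*
$$\tfrac12\|v(t)\|^2-\tfrac12\|v(0)\|^2=\int_0^tP(v)\,\mathrm ds\quad\text{for }t\le\mathfrak t,\tag{3.3}$$
*then $u=v+z$ is a solution with energy equality.*

*Proof.* The path $v$ is $C^1$ in $H^{-1}$, and $z$ is an Itô process in $H^1$. Since $\langle u,u\cdot\nabla z\rangle=\langle v,u\cdot\nabla z\rangle$, we get
$$\mathrm d\langle v,z\rangle=\big(\langle v,u\cdot\nabla z\rangle+\langle h-Av-v,z\rangle\big)\mathrm dt+\langle v,\mathrm dB\rangle,$$
$$\mathrm d\tfrac12\|z\|^2=(\varepsilon_B-\|z\|^2)\,\mathrm dt+\langle z,\mathrm dB\rangle.$$
Adding (3.3) gives $\mathrm d\frac12\|u\|^2=(\langle f-Au,u\rangle+\varepsilon_B)\,\mathrm dt+\langle u,\mathrm dB\rangle$. ∎

In the rest of this subsection, in Subsection 3.2 and in Sections 4–7, $z\in C(I;C^2)$ is a fixed path.

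**Definition 3.2.** A *subsolution of size $L$* consists of a velocity $V$ and a stress $R$ in $C(I;C^1)$ and a function $k\in C^1(I)$ with the following properties. With $U=V+z$,
$$\partial_tV+\mathbb P\operatorname{div}U^{\otimes2}=f+z+\mathbb P\operatorname{div}R,\qquad\|R\|_{L^1}\le c_0k.\tag{3.4}$$
With $D:=\int R:\nabla U-\dot k$,
$$\begin{gathered}\|f\|_1,\ \|z\|_2,\ \|V\|_1,\ \|R\|_1\le L,\qquad L^{-1}\le k\le L,\qquad L^{-1}\le D\le L,\\ \|z(t)-z(s)\|_1\le L|t-s|^{1/3}\quad\text{for }|t-s|\le1.\end{gathered}\tag{3.5}$$

Here $U$ is the large-scale flow, $k$ the small-scale energy and $D$ the rate of energy loss. All our theorems follow from the next statement.

**Proposition 3.3.** *There are $L_*,C_*$, depending on $\beta$ and $\gamma$, with the following property. Let $(V,R,k)$ be a subsolution of size $L\ge L_*$ and let $0<\nu\le L^{-C_*}$. Then there is a solution $v\in C(I;C^{\gamma'})$ of (3.1) with zero stress that satisfies (3.3) on $I$ and*
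$$\|v+z\|_\beta\le L^{C_*},\qquad\|v-V\|_{H^{-1}}\le L^{-3},\qquad\big|\tfrac12\|v-V\|^2-k\big|\le L^{-1}.\tag{3.6}$$
*The construction is causal in $(z,V,R,k)$.*

### 3.2. Outline of the convex integration scheme and main iterative proposition

A *triple of level $(\Theta,\delta)$* consists of a solution $v\in C^1(I;C^\infty)$, $R\in C(I;C^0)$ of (3.1) and a function $e\in C^1(I)$ such that
$$\|v\|_1\le\Theta,\qquad\|R\|_0\le\Theta^{-2\alpha}\delta,\qquad\big|e-\tfrac12\|v\|^2-\delta\big|\le\delta/2.\tag{3.7}$$
Its *residual dissipation* is $D=P(v)-\dot e$.

**Proposition 3.4.** *Let $\Theta$ be sufficiently large in terms of $\alpha$ and $\gamma$, and suppose that $\|z\|_2+\|h\|_1\le\Gamma$. Let $\Theta',\delta,\delta'>0$ and put*
$$\lambda=\frac{\Theta'}{\Gamma\delta^{1/2}},\qquad\mathfrak d=\nu\delta\lambda^{2\gamma}.$$
*Assume that*
$$\Theta'\le\Theta^2,\qquad\delta\le1,\qquad\mathfrak d\le1,\qquad\Gamma^8\Big(\frac{\delta\Theta}{\Theta'}+\frac1\Theta\Big)\le\delta'\le\frac\delta{12}.\tag{3.8}$$
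*Let $(v,R,e)$ be a triple of level $(\Theta,\delta)$ with $|D|\le\Gamma$. Then there is a causally constructed triple $(v',R',e')$ of level $(\Theta',\delta')$ with*
$$\|v'-v\|_\vartheta\le\Gamma\delta^{1/2}\lambda^\vartheta\qquad(0\le\vartheta\le1).\tag{3.9}$$
*Its residual dissipation $D'$ can be made to satisfy either one of the following.*

(a) $|D'-D|\le\Gamma^3\delta+\Gamma\mathfrak d$.

(b) *$D'$ equals any prescribed constant in $[0,\mathfrak d]$, provided that*
$$\Theta\ge K^2,\qquad\Gamma^2\delta\le\mathfrak d,\qquad\Gamma^{1/4}\mathfrak d\le D\le\Gamma^{3/4}\mathfrak d.\tag{3.10}$$

The iteration is started by the following result, which is proved in Section 7.

**Proposition 3.5.** *Let $(V,R,k)$ be a subsolution of sufficiently large size $L$, with rate $D$. Let $n\ge L^{100}$ and $\nu\le n^{-17}$. Then there is a causally constructed triple $(v_0,R_0,e_0)$ of level $(n^8,n^{-\gamma})$, with residual dissipation $D_0$, such that*
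$$|D_0-D|+\|v_0-V\|_{H^{-1}}+\big|\tfrac12\|v_0-V\|^2-k\big|\le n^{-1/2}.$$

*Proof of Proposition 3.3.* **Step 1: the levels.** Put $n=L^{1/\alpha}$ and
$$\Theta_0=n^8,\qquad\Theta_{q+1}=\Theta_q^{b_q},\qquad\sigma_q=\min\{\sigma,\gamma/8+q\alpha\},\qquad\delta_q=\Theta_q^{-\sigma_q}.$$
Then $\Gamma_0=L^8$, $\delta_0=n^{-\gamma}$ and $\sigma_q\geq100\alpha$. Also $\sigma_q=\sigma$ for $q\ge q_1:=\lceil1/\alpha\rceil$.

We take $b_q=1+\kappa$ except at one index $Q\ge q_1$. This index is chosen so large that $\Theta_Q^\alpha\ge1/\nu$ and $\Theta_Q\ge K^2$, and we set
$$b_Q=1+2\kappa+\alpha+\frac1{2\gamma}\Big(\frac{\log(1/\nu)}{\log\Theta_Q}-\frac\alpha2\Big)\in[1+\kappa,1+3\kappa].$$
For the step from $q$ to $q+1$ we have
$$\lambda_q=\Theta_q^{b_q+\sigma_q/2-\alpha},\qquad\mathfrak d_q=\nu\Theta_q^{2\gamma(b_q-\alpha)-(1-\gamma)\sigma_q}.$$
Hence
$$\Gamma_q\mathfrak d_q\le\nu\Theta_q\ \ (q<q_1),\qquad\mathfrak d_q=\nu\Theta_q^{-2\gamma(\kappa+\alpha)}\ \ (q\ge q_1,\ q\ne Q),\qquad\mathfrak d_Q=\Gamma_Q^{-1/2}.\tag{3.11}$$
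The number $\Theta_{q_1}$ is a fixed power of $L$. So for large $C_*$ and $L_*$ we have $\nu\le n^{-17}$, all $\mathfrak d_q\le1$, and
$$\sum_{q<Q}(\Gamma_q^3\delta_q+\Gamma_q\mathfrak d_q)\le\frac1{4L},\qquad\sum_{q\ge0}\Gamma_q\delta_q^{1/2}\le L^{-4}.\tag{3.12}$$
By (2.2), $\sigma_{q+1}b_q\le1-100\alpha$ and
$$\sigma_{q+1}b_q\le\sigma_qb_q+2\alpha\le\sigma_q+b_q-1-98\alpha .$$
Together with $\delta_{q+1}\le\delta_q^{1+\kappa}$, this verifies (3.8) at every step.

**Step 2: the iteration.** Start from Proposition 3.5 and use alternative (a) for $q<Q$. By (3.12), $(2L)^{-1}\le D_q\le2L$ for $q\le Q$. Since $\mathfrak d_Q=\Gamma_Q^{-1/2}$ and $\Gamma_Q\ge L^8$, the last condition in (3.10) holds at $q=Q$.

For $q\ge Q$ use alternative (b) with
$$D_{q+1}=\Gamma_{q+1}^{1/2}\mathfrak d_{q+1}.$$
This value is at most $\mathfrak d_q$, because $\mathfrak d_{q+1}\le\Theta_q^{-2\gamma\kappa^2}\mathfrak d_q$ and $\Gamma_{q+1}^{1/2}\le\Theta_q^\alpha$. It satisfies the last condition in (3.10) at the next step. The middle condition holds for all $q\ge Q$, since $\nu\lambda_q^{2\gamma}\ge\Theta_q^{2\gamma-\alpha}\ge\Gamma_q^2$.

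**Step 3: the limit.** For $q\ge q_1$, (3.9) gives
$$\|v_{q+1}-v_q\|_\vartheta\le\Theta_q^{\alpha+\vartheta b_q-(1-\vartheta)\sigma/2}.$$
By (2.2), the right side is at most $\Theta_q^{-\alpha}$ if $\vartheta=\beta$, and also if $\vartheta=\gamma'$ and $q\ne Q$. Thus $v_q\to v$ in $C^{\gamma'}$, uniformly on $I$, and $\|v\|_\beta\lesssim\Theta_{q_1}$.

Moreover $R_q\to0$, $e_q\to\frac12\|v\|^2$ and $D_q\to0$ uniformly. As $C^{\gamma'}\subset H^\gamma$, also $P(v_q)\to P(v)$ uniformly. We may therefore pass to the limit in (3.1) and in
$$e_q(t)-e_q(0)=\int_0^t\big(P(v_q)-D_q\big)\mathrm ds,$$
which gives (3.3). The remaining bounds in (3.6) follow from Proposition 3.5 and (3.12). ∎

### 3.3. Proof of the main results

Theorem 1.3 needs the following subsolution, which is constructed in Section 8.

**Proposition 3.6.** *Let $f=0$ and $G\ne0$. There are adapted processes $(V,R,k)$ on $[0,\infty)$ that satisfy (3.4), with $k\ge1$ and $\|R\|_{L^1}\le c_0k/2$, and have the following property. Let $W=\|V+z\|^2+k$ and let $\mathfrak t_L$ be the first time at which (3.5) fails. Then (1.3) holds for all large $L$.*

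*Proof of Theorem 1.3.* Apply Proposition 3.3 pathwise on $[0,\mathfrak t_L]$, and then Lemma 3.1. By (3.6),
$$\|u\|^2\le2\|V+z\|^2+4k+4/L\le5W.$$
In particular $\|u\|^2\lesssim L^2$ up to $\mathfrak t_L$, so the stochastic integral in $\mathcal D_u$ has mean zero.

For $1\le T\le e^{L^c/2}$, (1.3) gives $(T+L^2)\mathbf P(\mathfrak t_L\le T)\lesssim1$. Hence
$$\mathbf E\|u(T\wedge\mathfrak t_L)\|^2\lesssim\mathbf EW(T)+1\lesssim1,\qquad T-\mathbf E(T\wedge\mathfrak t_L)\lesssim1 .$$
Taking expectations in (1.2) proves (1.4). ∎

**Remark 3.7.** The energy equality does not restore uniqueness. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1/2$ on $[2,\infty)$. Both $(V,R,k)$ and $(V,R,k-\chi)$ are subsolutions of size $2L$ on $[0,\mathfrak t_L]$. For $\nu\le(2L)^{-C_*}$, the resulting solutions agree up to time $1\wedge\mathfrak t_L$ by causality. By (3.6) they differ at time $2$ on $\{\mathfrak t_L\ge2\}$.

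*Proof of Theorem 1.4.* Here $z=0$. Take
$$V=\varepsilon f/\|f\|^2,\qquad R=V^{\otimes2}-\mathcal Rf,\qquad k=E-\tfrac12\|V\|^2.$$
For large $E$ this is a subsolution of every sufficiently large size $L$, with $D=\langle f,V\rangle=\varepsilon$. By (3.6), the solution given by Proposition 3.3 satisfies $\frac12\|u\|^2=E+O(1/L)$ and $\langle f,u\rangle=\varepsilon+O(1/L)$. Choose $L$ large in terms of $\eta$ and use (1.2). ∎

*Proof of Theorem 1.5.* The map $u\mapsto\mathcal D_u$ is continuous for uniform convergence in probability. So (ii) implies the last assertion of the theorem and the monotonicity of $\mathcal D_u$. Passing to the limit in the weak formulation then gives (i).

Assume (i), with $\mathfrak s\le T$, and fix $\eta\in(0,1/2)$. For $\ell>0$ let $V=(u-z)_\ell$, $U=V+z$ and
$$R=U^{\otimes2}-(u^{\otimes2})_\ell+\mathcal R\big((f+z)_\ell-f-z\big).$$
The equation in (3.4) holds, and Itô's formula gives $\mathcal D_U(t)=\int_0^t\int R:\nabla U$. Define
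$$D(t)=\eta+\ell^{-1}\big(\mathcal D_u(t)-\mathcal D_u((t-\ell)_+)\big)\ge\eta,\qquad k(t)=(T+2)\eta+\mathcal D_U(t)-\int_0^tD\,\mathrm ds.$$
Then $D=\int R:\nabla U-\dot k$.

The path of $u$ is compact in $L^2$. Hence, as $\ell\to0$, we have $U\to u$ in $L^2$, $R\to0$ in $L^1$ and $k(t)\to(T+2-t)\eta$, uniformly on $[0,\mathfrak s]$ in probability. Choose $\ell$ small and then $L\ge1/\eta$ large. With probability at least $1-\eta$, the inequalities in (3.4) and (3.5), together with $k\le(T+3)\eta$ and $\|U-u\|^2\le\eta$, then hold on $[0,\mathfrak s]$. They hold almost surely at $t=0$, where all quantities are deterministic.

Stop at their first failure or at $\mathfrak s$. For all small $\nu$, Proposition 3.3 and Lemma 3.1 give a solution with energy equality such that $\|u^\nu-u\|^2\lesssim(T+1)\eta$. Letting $\eta\to0$ sufficiently slowly with $\nu$ proves (ii). ∎

*Proof of Corollary 1.6.* Choose $\gamma\in(\beta,1/3)$ with $\omega(2-2\gamma)<1$. Let $\mathsf m$ be smooth and nondecreasing on $(0,\infty)$, with $\mathsf m(s)=\frac12s^{2-2\gamma}$ for $s\le1$ and $\mathsf m(s)=1$ for $s\ge2$. Put
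$$\nu'=2\nu^{1-\omega(2-2\gamma)},\qquad\hat A_\nu(\xi)=\nu'|\xi|^{2\gamma}\mathsf m(\nu^\omega|\xi|).$$
This symbol equals $\nu|\xi|^2$ for $|\xi|\le\nu^{-\omega}$. The multipliers $\mathsf m(\nu^\omega\Lambda)$ satisfy uniform Mikhlin bounds, so they are uniformly bounded on Hölder spaces. Thus (2.1) holds with $\nu'$ in place of $\nu$ and $K=2\nu^{-\omega}$. Since $\nu'/2$ is a positive power of $\nu$, the preceding proofs apply with a larger $C_*$. ∎

## 4. Proof of Proposition 3.4—Step 1: Mollification and gluing

Set
$$\tau=(\Gamma\Theta)^{-1},\qquad\ell=\delta^{1/2}\tau,\qquad r=\Gamma^{-2}\delta=\ell^2\Theta^2 .$$
It follows from (3.8) that
$$\delta\Theta\ge\Gamma^8,\qquad\Theta'\ge\Gamma^8\Theta,\qquad\lambda\ell=\frac{\Theta'}{\Gamma^2\Theta}\ge\Gamma^6,\qquad\Theta\le\ell^{-1}\le\lambda\le\Theta^3.\tag{4.1}$$

### 4.1. Mollification

Let $u=v+z$ and $\tilde R=R_\ell+u_\ell^{\otimes2}-(u^{\otimes2})_\ell$. Then
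$$\partial_tv_\ell+\mathbb P\operatorname{div}u_\ell^{\otimes2}+Av_\ell=h_\ell+\mathbb P\operatorname{div}\tilde R .$$
By (A.1), $\|u_\ell\|_{1+s}\lesssim\Theta\ell^{-s}$ and $\|\tilde R\|_s\lesssim r\ell^{-s}$ for $s\ge0$. Define
$$\mathcal N(y)=\partial_ty+\mathbb P\operatorname{div}(u_\ell\otimes y+y\otimes u_\ell+y\otimes y).$$
If $\mathcal N(\tilde v-v_\ell)=\mathbb P\operatorname{div}(F-\tilde R)$, then $\tilde v$ solves (3.1) with stress $F+R^{\rm res}(\tilde v)$, where
$$R^{\rm res}(\tilde v)=(\tilde v+z)^{\otimes2}-(\tilde v+z_\ell)^{\otimes2}+\mathcal R(h_\ell-h)+A\mathcal R(\tilde v-v_\ell).\tag{4.2}$$
We have $\|z-z_\ell\|_0\lesssim\Gamma\ell^2\le\Theta^{-2}$ and $\|h-h_\ell\|_0\lesssim\Gamma\ell\le\Theta^{-1}$. Hence, whenever $\|\tilde v\|_0\prec\Theta$,
$$\|R^{\rm res}(\tilde v)\|_0\prec\Theta^{-1}+\|A\mathcal R(\tilde v-v_\ell)\|_0.\tag{4.3}$$

### 4.2. Gluing procedure

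As in [LLZ25], each local solution is started before it is used, which makes the gluing causal.

**Lemma 4.1.** *There are a velocity $y$ and a trace-free stress $\bar R$ in $C^1(I;C^\infty)$, with $\bar R$ supported in $\bigcup_iI_i\times\mathbb T^3$, such that $\mathcal N(y)=\mathbb P\operatorname{div}(\bar R-\tilde R)$. With $\bar u=u_\ell+y$,*
$$\mathcal Ry=\mathcal O(\tau r),\qquad\nabla\bar u=\mathcal O(\Theta),\qquad\bar R=\mathcal O_*(r).$$

*Proof.* For $i\ge0$ let $s_i=\max\{t_{i-1},0\}$. On $[s_i,t_{i+1}]\cap I$ we solve
$$\mathcal N(y_i)=-\mathbb P\operatorname{div}\tilde R,\qquad y_i(s_i)=0.$$
This is the Euler system with an additional transport term, a term of order zero and a force, all smooth in space. The energy method [MB02, Chapter 3] gives a unique local smooth solution, which continues as long as $\|y_i\|_1$ is bounded. It satisfies
$$(\partial_t+(u_\ell+y_i)\cdot\nabla)y_i=-y_i\cdot\nabla u_\ell-\nabla\pi-\operatorname{div}\tilde R,\qquad-\Delta\pi=\operatorname{div}\big(y_i\cdot\nabla(2u_\ell+y_i)+\operatorname{div}\tilde R\big).$$

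Let $0<\epsilon<\alpha/6$, so that $\ell^{-\epsilon}\le\Gamma^{1/2}$. Differentiate the first equation $N$ times and use (A.2), (A.3) and interpolation. For $N\ge1$ use also $\operatorname{div}(y_i\cdot\nabla y_i)=\operatorname{tr}(\nabla y_i)^2$ in the pressure. As long as $\|y_i\|_{1+\epsilon}\le\Theta$, this gives
$$\|y_i(t)\|_{N+\epsilon}\lesssim\int_{s_i}^t\Big(\Theta\ell^{-\epsilon}\big(\|y_i\|_{N+\epsilon}+\ell^{-N}\|y_i\|_\epsilon\big)+r\ell^{-N-1-\epsilon}\Big)\mathrm ds .$$
Since $\tau\Theta\ell^{-\epsilon}\le1$, Grönwall's inequality, applied first with $N=0$, yields
$$\|y_i\|_{N+\epsilon}\lesssim\tau r\ell^{-N-1-\epsilon}.\tag{4.4}$$
For $N=1$ the right side is at most $\Gamma^{-1/2}\Theta$. So the bootstrap closes and $y_i$ exists on the whole interval.

Next let $(\mathcal Ay)_{ab}=\Delta^{-1}(\partial_by_a-\partial_ay_b)$, $Z=\mathcal Ay_i$ and $\mathcal T=\mathcal A\operatorname{div}$. Then $\operatorname{div}Z=y_i$, $\mathcal TZ=Z$ and $\mathcal A\mathbb P=\mathcal A$. Because $Z$ is antisymmetric and $\operatorname{div}u_\ell=0$,
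$$u_\ell\cdot\nabla y_i+y_i\cdot\nabla u_\ell=\operatorname{div}(u_\ell\cdot\nabla Z+\mathcal Q),\qquad\mathcal Q_{ab}=Z_{jb}\partial_j(u_\ell)_a-Z_{aj}\partial_j(u_\ell)_b .$$
Applying $\mathcal A$ to the equation, we obtain, with $D_t=\partial_t+u_\ell\cdot\nabla$,
$$D_tZ=[u_\ell\cdot\nabla,\mathcal T]Z-\mathcal T(\mathcal Q+y_i^{\otimes2}+\tilde R).$$
By (A.2) and (4.4),
$$\|D_tZ\|_{N+\epsilon}\lesssim\Theta\ell^{-\epsilon}\big(\|Z\|_{N+\epsilon}+\ell^{-N}\|Z\|_\epsilon\big)+r\ell^{-N-\epsilon}.$$
Grönwall's inequality for $N=0$ and (4.4) for $N\ge1$ give $Z=\mathcal O(\tau r)$, and then $D_tZ=\mathcal O(r)$. By (A.2), the same bounds hold for $\mathcal Ry_i=\mathcal R\operatorname{div}Z$.

Let $(\chi_i)$ be a smooth partition of unity in time with $\chi_i=1$ on $[t_i-\tau/3,t_i+\tau/3]$, $\chi_i+\chi_{i+1}=1$ on $I_i$ and $|\partial_t^j\chi_i|\lesssim\tau^{-j}$. Put $y=\sum_i\chi_iy_i$. Let $\bar R$ vanish outside $\bigcup_i I_i$, and on $I_i$ let it be the trace-free part of
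$$\dot\chi_i\,\mathcal R(y_i-y_{i+1})-\chi_i(1-\chi_i)(y_i-y_{i+1})^{\otimes2}.$$
Expanding $\mathcal N(y)$ gives the stated equation.

We have $y=\mathcal O(\tau r/\ell)$, and $\tau r/\ell=\Gamma^{-1}\ell\Theta\le\ell/\tau$. Hence $\nabla\bar u=\mathcal O(\Theta)$, and $D_t$ may be replaced by $\bar D_t$ in the bounds above. So $\mathcal Ry_i=\mathcal O_*(\tau r)$ and $y_i=\mathcal O_*(\tau r/\ell)$. As $(\tau r/\ell)^2\le r$, we conclude that $\bar R=\mathcal O_*(r)$. ∎

### 4.3. The energy of the glued velocity

Let $\bar v=v_\ell+y$. Lemma 4.1 and (A.1) give
$$\|\bar v-v\|_0\prec\ell\Theta,\qquad\|\bar v\|_1\prec\Theta,\qquad\|\bar v-v\|_{H^s}\prec\ell^{1-s}\Theta\quad(|s|\le1).\tag{4.5}$$
Thus $\big|\|\bar v\|^2-\|v\|^2\big|\le\|\bar v+v\|_{H^1}\|\bar v-v\|_{H^{-1}}\prec r$, and the energy gap satisfies
$$g:=e-\tfrac12\|\bar v\|^2\in[\delta/3,2\delta].\tag{4.6}$$
By (2.1), $\|A\mathcal Ry\|_0\prec\nu\tau r\ell^{-2\gamma}\le\mathfrak d\tau$. So by (4.3), $\bar v$ solves (3.1) with a stress of size $\prec r+\Theta^{-1}$. Then (3.2) implies
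$$|\dot g|\prec|P(\bar v)-P(v)|+|D|+r\Theta+1.\tag{4.7}$$

## 5. Proof of Proposition 3.4—Step 2: Construction of the perturbation

This step is used again in Section 7, so we state it for general parameters. Let $\eta_i$ be the cutoffs in (A.4), and put
$$\bar\eta^2=\sum_i\eta_i^2,\qquad m(t)=\int\bar\eta^2\in[c_\eta,1].$$

**Lemma 5.1.** *Let $\Theta$ be large, $\tau,\ell\le1$ and $\Gamma\ell^{-1}\le\lambda\le\Theta^3$. Let $\bar u\in C(I;C^\infty)$ satisfy $\nabla\bar u=\mathcal O(\Gamma^{-1}\tau^{-1})$. Let $\bar R$ be a trace-free stress supported in $\bigcup_iI_i\times\mathbb T^3$ and let $\varrho>0$ be a function, both in $C^1(I;C^\infty)$. Assume that, for some $\mathsf a>0$,*
$$|\bar R|\le r_0\varrho,\qquad\bar R/\varrho=\mathcal O(1),\qquad\varrho^{1/2}=\mathcal O_*(\mathsf a),\qquad\varrho^{-1/2}\bar R=\mathcal O_*(\mathsf a).\tag{5.1}$$
*Then there are $w=\operatorname{curl}\Psi\in C^1(I;C^\infty)$ and stresses $R^{\rm osc},R^{\rm lin}$ such that*
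$$\mathbb P\operatorname{div}(w^{\otimes2}+\bar R)=\mathbb P\operatorname{div}R^{\rm osc},\qquad\bar D_tw+w\cdot\nabla\bar u=\operatorname{div}R^{\rm lin},\tag{5.2}$$
$$\|\Psi\|_s\prec\mathsf a\lambda^{s-1}\ \ (s\ge0),\qquad\|R^{\rm lin}\|_0\prec\frac{\mathsf a}{\lambda\tau},\qquad\|R^{\rm osc}\|_0+\Big|\|w\|^2-3\int\bar\eta^2\varrho\Big|\prec\frac{\mathsf a^2}{\lambda\ell}.\tag{5.3}$$
*The construction is causal, and $w(t)$ depends on $\varrho$ only through $\varrho(t,\cdot)$, smoothly.*

*Proof.* Replacing $\lambda$ by $\lceil\lambda\rceil$, we may assume that it is an integer. On $[t_{i-1},t_{i+2}]\cap I$ let $\Phi_i$ solve $\bar D_t\Phi_i=0$, with $\Phi_i=x$ at the left endpoint. Then $\det\nabla\Phi_i=1$ and $\bar D_t\nabla\Phi_i=-\nabla\Phi_i\nabla\bar u$. By (A.3), $\nabla\Phi_i-\mathrm{Id}=\mathcal O_*(\Gamma^{-1})$. Since $\bar u$ has zero mean, $\bar u=\mathcal O(1/\tau)$, and so $\eta_i=\mathcal O_*(1)$.

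With the notation of (A.5), define
$$a_{ij}=\eta_i\varrho^{1/2}\,\mathsf g_j\big(\nabla\Phi_i(\mathrm{Id}-\bar R/\varrho)\nabla\Phi_i^T\big),\qquad\Psi=\lambda^{-1}\sum_{i,j}a_{ij}\nabla\Phi_i^T\Psi_j(\lambda\Phi_i).$$
The argument of $\mathsf g_j$ lies within $2r_0$ of the identity. By (5.1),
$$\varrho^{1/2}\bar D_t(\bar R/\varrho)=\bar D_t(\varrho^{-1/2}\bar R)-(\bar R/\varrho)\bar D_t\varrho^{1/2}=\mathcal O(\mathsf a/\tau).$$
The chain rule therefore gives $a_{ij}=\mathcal O_*(\mathsf a)$. The bound for $\Psi$ follows.

Put $\xi_{ij}=(\nabla\Phi_i)^{-1}\xi_j$. For volume-preserving $\Phi$ one has $\operatorname{curl}(\nabla\Phi^TF(\Phi))=(\nabla\Phi)^{-1}(\operatorname{curl}F)(\Phi)$. Thus $w=w^{(p)}+w^{(c)}$, where
$$w^{(p)}=\sum_{i,j}a_{ij}\xi_{ij}\phi_j(\lambda\Phi_i),\qquad w^{(c)}=\lambda^{-1}\sum_{i,j}\nabla a_{ij}\times\big(\nabla\Phi_i^T\Psi_j(\lambda\Phi_i)\big).$$

Let $\phi$ be a fixed smooth periodic function of mean zero, and let $F=\mathcal O(X)$. Expand $\phi$ in a Fourier series and apply (A.6), with $N$ so large that $\Gamma^N\ge\Theta^3$. This gives
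$$\|\mathcal R(F\phi(\lambda\Phi_i))\|_0+\Big|\int F\phi(\lambda\Phi_i)\Big|\prec X/\lambda.\tag{5.4}$$

At each time, $w$ is a sum of a bounded number of terms $F\phi(\lambda\Phi_i)$ with $F=\mathcal O_*(\mathsf a)$. Since $\bar D_t\Phi_i=0$, the field $\bar D_tw+w\cdot\nabla\bar u$ is a sum of such terms with $F=\mathcal O(\mathsf a/\tau)$. It has zero mean. We let $R^{\rm lin}$ be its image under $\mathcal R$ and apply (5.4).

The terms of $w^{(p)}$ have disjoint supports, and $\bar\eta^2=1$ on the support of $\bar R$. Hence (A.5) gives
$$(w^{(p)})^{\otimes2}+\bar R=\bar\eta^2\varrho\,\mathrm{Id}+\sum_{i,j}a_{ij}^2\,\xi_{ij}^{\otimes2}\,(\phi_j^2-1)(\lambda\Phi_i).\tag{5.5}$$
The derivative of $\phi_j(\lambda\Phi_i)$ along $\xi_{ij}$ vanishes. So we may take
$$R^{\rm osc}=\sum_{i,j}\mathcal R\Big(\operatorname{div}(a_{ij}^2\xi_{ij}^{\otimes2})\,(\phi_j^2-1)(\lambda\Phi_i)\Big)+w^{\otimes2}-(w^{(p)})^{\otimes2}.$$
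Its bound follows from (5.4) and $\|w^{(c)}\|_0\prec\mathsf a/(\lambda\ell)$. The bound for the energy follows in the same way after integrating the trace of (5.5). ∎

We return to the parameters of Section 4. Call $\rho\in C^1(I)$ *admissible* if
$$\delta/4\le\rho\le\Gamma\delta,\qquad|\dot\rho|\le2\delta\Theta.$$
Then $|\dot\rho|\le\rho/\tau$. By Lemma 4.1, the function $\varrho=2\rho/(3m)$ satisfies (5.1) with $\mathsf a=\sup\rho^{1/2}$, and $3\int\bar\eta^2\varrho=2\rho$. We denote the resulting perturbation by $w_\rho$.

The field $w_\rho(t)$ depends on $\rho$ only through the number $\rho(t)$. Applying (5.3) to constant functions $\rho$, we obtain at each time
$$\rho\le\|w_\rho\|^2\le3\rho,\qquad\|w_\rho\|_{H^s}\prec\rho^{1/2}\lambda^s\quad(|s|\le1).\tag{5.6}$$

## 6. Proof of Proposition 3.4—Step 3: Inductive estimates

### 6.1. Estimates on the velocity, the stress and the energy

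For an admissible $\rho$, to be chosen in Subsection 6.3, set
$$v'=\bar v+w_\rho,\qquad e'=\tfrac12\|\bar v\|^2+\rho+\delta'.$$
By Lemma 4.1 and (5.2), $\mathcal N(y+w_\rho)=\mathbb P\operatorname{div}(R^{\rm osc}+R^{\rm lin}-\tilde R)$. So $v'$ solves (3.1) with
$$R'=R^{\rm osc}+R^{\rm lin}+R^{\rm res}(v').$$
Since $\mathsf a\le(\Gamma\delta)^{1/2}$, we have
$$\mathsf a\lambda\le\Gamma^{-1/2}\Theta',\qquad\frac{\mathsf a}\lambda\le\frac{\Gamma^{3/2}\delta}{\Theta'}\le\frac\delta\Theta,\qquad\frac{\mathsf a}{\lambda\tau}+\frac{\mathsf a^2}{\lambda\ell}\le\frac{2\Gamma^3\delta\Theta}{\Theta'}.\tag{6.1}$$
By (4.5) and (5.3), $\|v'-v\|_j\prec(\Gamma\delta)^{1/2}\lambda^j$ for $j=0,1$. This proves (3.9) and $\|v'\|_1\le\Theta'$.

By (2.1) and (A.2), $\|A\mathcal Rw_\rho\|_0\prec\nu\mathsf a\lambda^{2\gamma-1}\le\mathfrak d/\Theta$. Combining (4.3), (5.3), (6.1) and (3.8), we get
$$\|R'\|_0\prec\frac{\Gamma^3\delta\Theta}{\Theta'}+\frac1\Theta\le\Gamma^{-5}\delta'.$$
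Hence $\|R'\|_0\le\Gamma^{-4}\delta'\le(\Theta')^{-2\alpha}\delta'$. Finally,
$$\big|e'-\tfrac12\|v'\|^2-\delta'\big|\le\big|\rho-\tfrac12\|w_\rho\|^2\big|+\|\bar v\|_{H^1}\|w_\rho\|_{H^{-1}}\prec\frac{\Gamma^3\delta\Theta}{\Theta'}\le\Gamma^{-5}\delta'.$$
Thus $(v',R',e')$ has level $(\Theta',\delta')$ for every admissible $\rho$.

### 6.2. Estimates on the work and the dissipation

**Lemma 6.1.** *At every time, and for every number $\rho\in[\delta/4,\Gamma\delta]$,*
$$|P(\bar v)-P(v)|+\big|P(\bar v+w_\rho)-P(v)+\langle Aw_\rho,w_\rho\rangle\big|\prec\Gamma^2\delta+\mathfrak d,\tag{6.2}$$
$$\mathfrak d\rho/\delta\prec\langle Aw_\rho,w_\rho\rangle\prec\mathfrak d\rho/\delta.\tag{6.3}$$

*Proof.* Let $w$ be $0$ or $w_\rho$, and put $\varphi=\bar v-v+w$. By (4.5), (5.6) and (6.1),
$$\|\varphi\|^2\prec\Gamma\delta,\qquad\|\bar v-v\|_{H^s}+\|w\|_{H^s}\prec\lambda^{1+s}\delta/\Theta\quad(|s|\le1).$$
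The part of $P(v+\varphi)-P(v)$ that does not come from $\langle A\cdot,\cdot\rangle$ is
$$\langle h-u\cdot\nabla z,\varphi\rangle-\langle v,\varphi\cdot\nabla z\rangle-\langle\varphi,\varphi\cdot\nabla z\rangle.\tag{6.4}$$
Its size is $\lesssim\Gamma\Theta\|\varphi\|_{H^{-1}}+\Gamma\|\varphi\|^2\prec\Gamma^2\delta$. The other part equals
$$-\langle Aw,w\rangle-\langle A(v+\bar v),\bar v-v\rangle-2\langle A\bar v,w\rangle .$$
Its last two terms have size $\prec\nu\Theta\big(\|\bar v-v\|_{H^{2\gamma-1}}+\|w\|_{H^{2\gamma-1}}\big)\prec\mathfrak d$. This proves (6.2).

The upper bound in (6.3) follows from (5.6). For the lower bound, combine (5.6) with the interpolation inequality
$$\|w_\rho\|^{1+\gamma}\le\|w_\rho\|_{H^\gamma}\|w_\rho\|_{H^{-1}}^\gamma$$
to get $\rho\lambda^{2\gamma}\prec\|w_\rho\|_{H^\gamma}^2$. This is the claim when $A=\nu\Lambda^{2\gamma}$. ∎

For a general operator satisfying (2.1), the only change in Lemma 6.1 is that the lower bound in (6.3) requires $\Theta\ge K^2$. Indeed, $\langle Aw_\rho,w_\rho\rangle\ge\nu(\|w_\rho\|_{H^\gamma}^2-3\rho K^{2\gamma})$, and then $K^{2\gamma}\le\Theta^{-\gamma}\lambda^{2\gamma}$. We use that lower bound only under (3.10).

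Inserting (6.2) into (4.7) and using $\delta\Theta\ge\Gamma^8$, we find $|\dot g|\prec\Gamma^{-2}\delta\Theta$. Hence
$$|\dot g|\le\delta\Theta.\tag{6.5}$$

### 6.3. The feedback equation

We look for $\rho$ in the form $\rho=g-\delta'+\zeta$. By (4.6) and (6.5), it is admissible if $\zeta\in C^1(I)$ and
$$0\le\zeta\le\Gamma\delta/2,\qquad|\dot\zeta|\le\delta\Theta.\tag{6.6}$$
With this choice $e'=e+\zeta$, and therefore
$$D'=D+P(v')-P(v)-\dot\zeta.\tag{6.7}$$

For alternative (a), take $\zeta=0$. Then $\rho\le2\delta$, and Lemma 6.1 gives $|D'-D|\prec\Gamma^2\delta+\mathfrak d$, as required.

For alternative (b), let $D_*\in[0,\mathfrak d]$ be the prescribed constant. We solve
$$\dot\zeta=F(t,\zeta):=D(t)-D_*+P\big(\bar v(t)+w_{g(t)-\delta'+\zeta}(t)\big)-P(v(t)),\qquad\zeta(0)=0.$$
On $I\times[0,\Gamma\delta/2]$ the function $F$ is continuous and locally Lipschitz in $\zeta$. Since $\Gamma^2\delta\le\mathfrak d$, (6.2) gives
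$$\big|F-D+\langle Aw_\rho,w_\rho\rangle\big|\prec\mathfrak d .$$

At $\zeta=0$ we have $\rho\le2\delta$, so $\langle Aw_\rho,w_\rho\rangle\prec\mathfrak d$. As $D\ge\Gamma^{1/4}\mathfrak d$, it follows that $F(t,0)>0$.

At $\zeta=\Gamma\delta/2$ we have $\rho\ge\Gamma\delta/2$, so $\langle Aw_\rho,w_\rho\rangle\ge\Gamma^{7/8}\mathfrak d$ by (6.3). As $D\le\Gamma^{3/4}\mathfrak d$, it follows that $F(t,\Gamma\delta/2)<0$.

The solution therefore exists on all of $I$ and stays in $[0,\Gamma\delta/2]$. Also $|F|\prec\Gamma\mathfrak d\le\Gamma^{-7}\delta\Theta$, so (6.6) holds. By (6.7), $D'=D_*$.

Every operation in Sections 4–6 either acts at a fixed time or solves a uniquely solvable evolution equation forward in time, with continuous dependence on the data. So the construction is causal. This completes the proof of Proposition 3.4. ∎

## 7. Construction of the first iterate

We prove Proposition 3.5. The stress of a subsolution is controlled by $k$ only in $L^1$, so the amplitude must now vary in space. We use the parameters
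$$\Theta=n^8,\qquad\tau=\ell=n^{-3},\qquad\lambda=n^6,\qquad\mathsf a=n.$$
Write $F^n$ for the mollification of $F$ at scale $1/n$. Call a quantity *small* if it is $\prec L^{10}/n$. A bounded number of small quantities have sum at most $n^{-1/2}$ when $L$ is large.

### 7.1. Concentration of the stress in time

Take $R$ trace-free. Fix $\psi\in C_c^\infty((1/3,2/3))$ with $0\le\psi\le4$ and integral one. Define
$$\bar R(t)=\sum_{i\ge1}\frac1\tau\psi\Big(\frac{t-t_i}\tau\Big)\int_{t_{i-1}}^{t_i}R^n\,\mathrm ds,\qquad Y(t)=\int_0^t(\bar R-R^n)\,\mathrm ds,\qquad y=\mathbb P\operatorname{div}Y.$$
These are causal, and $\bar R$ is supported in $\bigcup_iI_i\times\mathbb T^3$. The integral defining $Y$ telescopes, so $\|Y\|_N\le2\tau\sup_t\|R^n\|_N$. Hence
$$\|\bar R\|_N+\tau\|\partial_t\bar R\|_N\lesssim Ln^N,\qquad\|y\|_N\lesssim\|Y\|_{N+2}\lesssim Ln^{N-2}.$$
Put $\bar v=V^n+y$ and $\bar u=U^n+y$. Then $\|\bar u\|_{N+1}\lesssim Ln^N$ and $\|\bar v-V\|_0+\|\bar u-U\|_0\lesssim L/n$. By (3.4),
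$$\partial_t\bar v+\mathbb P\operatorname{div}(U^{\otimes2})^n=(f+z)^n+\mathbb P\operatorname{div}\bar R.\tag{7.1}$$
Since $|\dot k|\lesssim L^2$ and $k\ge1/L$, we have $k(s)\le\frac54k(t)$ for $|s-t|\le2\tau$. Therefore $\|\bar R\|_{L^1}\le5c_0k$.

### 7.2. The perturbation

Let
$$\varrho_0=r_0^{-1}\big(|\bar R|^2+c_0^2k^2\big)^{1/2},\qquad\varrho=\varrho_0+\frac1m\Big(\frac23k-\int\bar\eta^2\varrho_0\Big).$$
We have $\int\varrho_0\le6c_0k/r_0=k/3$. Hence
$$\varrho\ge\varrho_0\ge|\bar R|/r_0,\qquad L^{-1}\lesssim\varrho\lesssim L,\qquad3\int\bar\eta^2\varrho=2k.$$
By the chain rule, each spatial derivative of $\bar R/\varrho$, $\varrho^{1/2}$ or $\varrho^{-1/2}\bar R$ costs at most a factor $L^2n\le\ell^{-1}$. One material derivative costs at most $L^3/\tau$. So (5.1) holds with $\mathsf a=n$.

Lemma 5.1 now gives $w$ such that $R^{\rm osc}$, $R^{\rm lin}$ and $\frac12\|w\|^2-k$ are small, and $\|w\|_{H^{-1}}\prec n^{-5}$. Set $v_0=\bar v+w$. Then $\|v_0\|_0\prec n$ and $\|v_0\|_1\prec n^7$. Both $\|v_0-V\|_{H^{-1}}$ and $\frac12\|v_0-V\|^2-k$ are small.

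By (7.1) and (5.2), $v_0$ solves (3.1) with
$$R_0=R^{\rm osc}+R^{\rm lin}+\big(\bar u^{\otimes2}-(U^{\otimes2})^n\big)+\big((v_0+z)^{\otimes2}-(v_0+z^n)^{\otimes2}\big)+\mathcal R\big((f+z)^n-h+Av_0\big).$$
Each of the five terms is small. For the fourth we use $\|z-z^n\|_0\lesssim Ln^{-2}$, and for the fifth $\nu\le n^{-17}$. As $16\alpha+\gamma<1/2$, the first two bounds in (3.7) hold at level $(n^8,n^{-\gamma})$.

### 7.3. Estimates on the energy

The exchange of energy between $w$ and $z$ is not small at this step. We treat it by mollifying the noise in time and integrating by parts, following [LLZ25]. Let $z^\tau(t)=\tau^{-1}\int_{t-\tau}^tz(s_+)\,\mathrm ds$. By (3.5),
$$\|z^\tau-z\|_1+\tau\|\partial_tz^\tau\|_1\le2L\tau^{1/3}=2L/n.\tag{7.2}$$
Define
$$e_0=\tfrac12\|V\|^2+k+n^{-\gamma}+\int Y:\nabla z^\tau .$$
Then $e_0-\frac12\|v_0\|^2-n^{-\gamma}$ is small, which gives the last bound in (3.7).

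Let $P^0=\langle f+z,V\rangle-\langle V,U\cdot\nabla z\rangle$. Testing (3.4) with $V$ and using the definition of $D$, we obtain
$$\dot e_0=P^0-D+\int R:\nabla z+\int(\bar R-R^n):\nabla z^\tau+\int Y:\nabla\partial_tz^\tau .$$
By (7.2), this equals $P^0-D+\int\bar R:\nabla z$ up to a small error.

Now expand $P(v_0)$ around $V$ as in (6.4). The terms linear in $v_0-V$ and the terms containing $A$ are small. Up to a small error, $P(v_0)$ therefore equals
$$P^0-\int w^{\otimes2}:\nabla z=P^0+\int(\bar R-R^{\rm osc}):\nabla z,$$
where we tested (5.2) with $z$. It follows that $D_0-D=P(v_0)-\dot e_0-D$ is small. This proves Proposition 3.5. ∎

## 8. Construction of a subsolution for white-in-time forcing

We prove Proposition 3.6. Constants in this section may depend on $G$.

### 8.1. The large-scale system

Let $\theta\in(0,1)$ be small and $M\ge1$ large. For a velocity $U\in H^3$ and $k>0$ put
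$$H=1+\|\nabla U\|^2,\qquad W=\|U\|^2+k,\qquad\mu=\theta W^{-1/2},\qquad J=e^{(\theta/H)^2\Delta}.$$
Let $S$ be the symmetric gradient of $JU$, let $\Pi=H^{-1}\int|S|^3$, and define
$$R=U^{\otimes2}-J\big((JU)^{\otimes2}\big)+\frac{\theta k}HJ(|S|S)-\mu\mathcal RU .$$
The first two terms do no work on $U$. Hence
$$\int R:\nabla U=\theta k\Pi+\mu\|U\|^2\ge0.$$
We solve, with $U(0)=0$ and $k(0)=2$,
$$\mathrm dU=\mathbb P\operatorname{div}(R-U^{\otimes2})\,\mathrm dt+\mathrm dB,\qquad\dot k=\theta k\Pi+\mu\|U\|^2-D,\qquad D=\frac{\mu(k-1)}M.\tag{8.1}$$
Because $J$ is smoothing, the drift is Lipschitz on bounded subsets of $H^3\times[1/2,\infty)$. So there is a unique adapted solution up to an explosion time, and $k>1$. The field $V=U-z$ satisfies the equation in (3.4).

We have
$$\big\|U^{\otimes2}-J\big((JU)^{\otimes2}\big)\big\|_{L^1}\lesssim\frac\theta H\|U\|\|\nabla U\|\lesssim\theta,\qquad\|J(|S|S)\|_{L^1}\le H,\qquad\mu\|\mathcal RU\|_{L^1}\lesssim\theta.$$
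Thus $\|R\|_{L^1}\lesssim\theta k$. We fix $\theta$ so that $\|R\|_{L^1}\le c_0k/2$.

### 8.2. Lyapunov functions

Write $\mathscr LZ$ for the drift of an Itô process $Z$. From (8.1),
$$\mathscr LW=-\theta k\Pi-\mu\|U\|^2-D+2\varepsilon_B\le-\mu W/M+C.\tag{8.2}$$
In the drift of $H$, the transport term contributes at most $2\int|\nabla JU|^3$. By Korn's inequality in $L^3$, this is at most $C_1\Pi H$. The eddy viscosity contributes
$$-\frac{2\theta k}H\sum_j\int\partial_j(|S|S):\partial_jS\le0 .$$
Hence $\mathscr LH\le C_1\Pi H-2\mu H+C$. On the other hand, $\dot k/k\ge\theta\Pi-\mu/M$. Fix $M\ge C_1/\theta$. Then $X=Hk^{-M}$ satisfies
$$\mathscr LX\le-\mu X+C.\tag{8.3}$$
Since $\|J\|_{L^1\to H^4}\lesssim H^6$, we also have
$$\mathscr L\|U\|_{H^3}^2\le-\mu\|U\|_{H^3}^2+C\mu^{-1}H^{12}(H+k)^2,\qquad\mathscr L\|z\|_{H^{s_0}}^2\le-\|z\|_{H^{s_0}}^2+C.\tag{8.4}$$
Each of the four processes $Z$ in (8.2)–(8.4) has quadratic variation of rate at most $C_2Z$.

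**Lemma 8.1.** *Let $Z\ge0$ be an Itô process whose quadratic variation has rate at most $C_2Z$. Suppose that $Z(0)\le F_0$ and $\mathscr LZ\le F_0-\mu_0Z$ up to a stopping time $\mathfrak s$, where $0<\mu_0\le1$. Then*
$$\mathbf P\Big(\sup_{t\le T\wedge\mathfrak s}Z\ge x\Big)\le(1+T)\,e^{(3F_0-\mu_0x)/C_2}.$$

*Proof.* Let $a=\mu_0/C_2$. By Itô's formula,
$$\mathscr Le^{aZ}\le ae^{aZ}(F_0-\mu_0Z/2)\le aF_0e^{2F_0/C_2}\le e^{3F_0/C_2}.$$
Stop when $Z$ reaches $x$, take expectations and use Markov's inequality. ∎

### 8.3. Estimates on the stopping times

Let $N$ be a large integer. Call an event *negligible* if its probability is at most $C(1+T)e^{-cN}$.

Until $W$ reaches $N^2$ we have $\mu\ge\theta/N$. We apply Lemma 8.1 successively to the processes in (8.2)–(8.4), each time stopping when one of the earlier bounds fails and localizing before the explosion time. Outside a negligible event, we obtain on $[0,T]$
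$$W\le N^2,\qquad X\le N^2,\qquad H\le N^{2+2M},\qquad\|U\|_{H^3}\le N^{C},\qquad\|z\|_{H^{s_0}}\le N.\tag{8.5}$$
In particular there is no explosion.

Apply Fernique's theorem to the increments of $B$ on the intervals $[j,j+2]$, and use $z(t)-z(s)=B(t)-B(s)-\int_s^tz$. This shows that the Hölder constant of $z$ in (3.5) is $\lesssim N$ outside a negligible event. Moreover,
$$\|R\|_1\lesssim kH(1+\|U\|_{H^3}^2),\qquad D\le k\le N^2 .$$
So all the upper bounds in (3.5) hold with $L$ equal to a fixed power of $N$.

It remains to bound $D$ from below. Choose a smooth unit vector $\mathsf e\in L^2_\sigma$ with $G^*\mathsf e\ne0$. While $W\le N^2$, the drift of $\langle U,\mathsf e\rangle$ is $O(N^2)$. Divide time into intervals of length $\iota=N^{-5}$. On each of them the drift contributes at most $\sqrt\iota$.

Call such an interval $[s,s+\iota]$ *good* if $\langle B(t)-B(s),\mathsf e\rangle$ stays within $\sqrt\iota$ of $0$ on its first third, and within $\sqrt\iota$ of $10\sqrt\iota$ on its last third. These events are independent. By Brownian scaling, their common probability is positive and independent of $N$. So outside a negligible event, each $[j,j+1]$ with integer $0\le j\le T$ contains a good interval.

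One of the numbers $\langle U(s),\mathsf e\rangle$ and $\langle U(s),\mathsf e\rangle+10\sqrt\iota$ has modulus at least $5\sqrt\iota$. On a good interval we therefore have $|\langle U,\mathsf e\rangle|\ge3\sqrt\iota$ throughout the first or the last third, and $\int_s^{s+\iota}\|U\|^2\ge\iota^2$. By (8.1),
$$\frac{\mathrm d}{\mathrm dt}(k-1)\ge\frac\theta N\|U\|^2-(k-1),\qquad k(0)-1=1.$$
Integrating over $[(t-2)_+,t]$ gives $k-1\gtrsim N^{-11}$ on $[0,T]$. Hence $D\gtrsim N^{-12}$.

Thus (3.5) holds on $[0,T]$ outside a negligible event whenever $L\ge N^{C}$. This proves the second estimate in (1.3).

Finally, (8.2) gives $\mathscr L\sqrt W\le-\theta/(2M)+C/\sqrt W$, and the quadratic variation of $\sqrt W$ has bounded rate. For small $c>0$ there is therefore $c'>0$ such that
$$\mathscr Le^{c\sqrt W}\le-c'e^{c\sqrt W}+C .$$
Applying localization and Fatou's lemma to $e^{c't}e^{c\sqrt{W}}$ gives the first estimate in (1.3). This proves Proposition 3.6. ∎

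## Appendix A. Some technical tools of convex integration

Below, $N\ge0$ is an integer and $\epsilon\in(0,1)$. The inverse divergence $\mathcal R$ [BDSV19, Section 4] is a homogeneous Fourier multiplier of order $-1$ with values in the symmetric trace-free matrices. It satisfies $\operatorname{div}\mathcal RF=F-\int F$ and is bounded on $C^0$ and on $L^2$.

**(A.1) Mollification** ([CET94], [BDSV19, Appendix A]). For $s\ge0$ and $j=1,2$,
$$\|F_\ell\|_{N+s}\lesssim\ell^{-s}\|F\|_N,\qquad\|F-F_\ell\|_0\lesssim\ell^j\|F\|_j,\qquad\|(FF')_\ell-F_\ell F'_\ell\|_s\lesssim\ell^{2-s}\|F\|_1\|F'\|_1 .$$
By Plancherel's theorem, $\|F-F_\ell\|_{H^s}\lesssim\ell^{1-s}\|F\|_{H^1}$ for $|s|\le1$.

**(A.2) Singular integrals** ([BDSV19, Propositions C.1 and D.1]). A Fourier multiplier $\mathcal T$ with a smooth homogeneous symbol of degree zero is bounded on $C^{N+\epsilon}$. For divergence-free $b$,
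$$\|[b\cdot\nabla,\mathcal T]F\|_{N+\epsilon}\lesssim\|b\|_{1+\epsilon}\|F\|_{N+\epsilon}+\|b\|_{N+1+\epsilon}\|F\|_\epsilon .$$

**(A.3) Transport** ([BDSV19, Appendix B]). Let $(\partial_t+b\cdot\nabla)F=F'$ on $[s,t]$, with $(t-s)\sup\|b\|_1\le1$. Then
$$\|F(t)\|_\epsilon\lesssim\|F(s)\|_\epsilon+\int_s^t\|F'\|_\epsilon .$$
If $(\partial_t+b\cdot\nabla)\Phi=0$ and $\Phi(s,x)=x$, then $\|\nabla\Phi(t)-\mathrm{Id}\|_N\lesssim(t-s)\sup\|\nabla b\|_N$.

**(A.4) Space-time cutoffs** ([BDSV19, Lemma 5.3]). There are smooth functions $\eta_i:\mathbb R\times\mathbb T^3\to[0,1]$, $i\in\mathbb Z$, with disjoint supports. Each equals $1$ on $I_i\times\mathbb T^3$ and is supported in $(t_i-\tau/3,t_{i+1}+\tau/3)\times\mathbb T^3$. They satisfy $\|\partial_t^j\eta_i\|_N\lesssim\tau^{-j}$ and $\sum_i\int\eta_i^2\ge c_\eta$ for a universal $c_\eta>0$.

**(A.5) Mikado flows** ([DS17, Section 2]). There are $r_0>0$, finitely many $\xi_j\in\mathbb Z^3$ and smooth functions $\mathsf g_j$ such that
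$$\mathsf M=\sum_j\mathsf g_j(\mathsf M)^2\,\xi_j\otimes\xi_j\quad\text{for all symmetric }\mathsf M\text{ with }|\mathsf M-\mathrm{Id}|\le2r_0 .$$
There are $\phi_j\in C^\infty(\mathbb T^3)$ with disjoint supports such that $\xi_j\cdot\nabla\phi_j=0$, $\int\phi_j=0$ and $\int\phi_j^2=1$. Moreover, $\xi_j\phi_j=\operatorname{curl}\Psi_j$ for smooth periodic fields $\Psi_j$ of mean zero.

**(A.6) Stationary phase** ([DS17, Lemma 2.2], [BDSV19, Proposition C.2]). Let $\Phi-x$ be smooth and periodic with $|\nabla\Phi-\mathrm{Id}|\le1/2$. For $\xi\in2\pi\mathbb Z^3\setminus\{0\}$ and $N\ge1$,
$$\Big|\int Fe^{\mathrm i\xi\cdot\Phi}\Big|\lesssim\frac{\|F\|_N+\|F\|_0\|\nabla\Phi\|_N}{|\xi|^N},$$
$$\|\mathcal R(Fe^{\mathrm i\xi\cdot\Phi})\|_\epsilon\lesssim\frac{\|F\|_0}{|\xi|^{1-\epsilon}}+\frac{\|F\|_{N+\epsilon}+\|F\|_0\|\nabla\Phi\|_{N+\epsilon}}{|\xi|^{N-\epsilon}} .$$
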